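\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{claim}[equation]{Claim}

\newcommand{\kk}{\Bbbk}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\qgr}{qgr}

\title{Noncommutative surfaces and the strong noetherian property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

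\begin{abstract}
Na\"ive blow-up algebras are noetherian but not strongly noetherian, and
Nevins and Sierra showed that their point modules are parameterized by an
infinite blow-up. We determine how typical this is. A noetherian connected
graded algebra is strongly noetherian exactly when all of its Hilbert functors
are projective schemes. If it is not, then it contains, in a precise sense, the
function field of a commutative surface. Our main result is that a
noncommutative projective surface (a noetherian connected graded domain of
Krull dimension at most $3$ and GK-dimension less than $4$) is strongly
noetherian unless it is birationally PI, and that any failure is visible in the
moduli of fat points. No homological hypothesis is needed. For threefolds,
points no longer suffice: we construct a noetherian domain of GK-dimension $4$,
generated in degree one, that is not strongly noetherian although all of its
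point and fat point functors are projective schemes.
\end{abstract}

\maketitle

\section{Introduction}\label{INTRO}

Since the work of Artin--Tate--Van den Bergh \cite{ATV}, the standard way to
find the geometry in a noncommutative graded ring has been to parameterize its
modules. For this one needs the parameter spaces to exist. Let $\kk$ be an
uncountable algebraically closed field. A $\kk$-algebra $A$ is \emph{strongly
right noetherian} if $A\otimes_\kk C$ is right noetherian for every commutative
noetherian $\kk$-algebra $C$. Artin--Small--Zhang \cite{ASZ} proved that such
algebras satisfy generic flatness. When $A$ is also connected graded,
Artin--Zhang \cite{AZ2} proved that the graded factor modules of $A$ with a
given Hilbert function form a projective scheme. If moreover $A$ is generated
in degree one, Rogalski--Zhang \cite{RZ} obtain a canonical map from $A$ to a
twisted homogeneous coordinate ring.

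The hypothesis is a real one. Rogalski \cite{Ro1} found noetherian connected
graded domains of GK-dimension $3$ that are not strongly noetherian, and these
were the first of the \emph{na\"ive blow-ups} of \cite{KRS,RS1}.
Nevins--Sierra \cite{NS1} explained what happens to their point modules: the
projective point scheme is replaced by an infinite blow-up. In \cite{NS2} they
showed how to recover a na\"ive blow-up from a point space of this shape, and
they proposed the geometry of points as a tool for studying noetherian algebras
that are not strongly noetherian.

This raises two questions. Does a failure of the strong noetherian property
always show itself in moduli, and in particular in moduli of points? And can it
happen at all in the absence of commutative geometry? Na\"ive blow-ups start
from a commutative variety of dimension at least $2$. For a noncommutative
surface of unknown birational type, it has not been known whether Hilbert
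schemes are available. We answer both questions.

Let $A$ be a right noetherian connected graded $\kk$-algebra. For a function
$h:\mathbb N\to\mathbb N$, let $\Hilb_h$ be the functor of flat families of
graded factor modules of $A$ with Hilbert function $h$. The case $h=1$ gives
point modules, and bounded $h$ gives fat points. We begin with a converse to
the theorems of \cite{ASZ} and \cite{AZ2}.

\begin{theorem}\label{ithm-hilb}
The following are equivalent:
\begin{enumerate}
\item $A$ is strongly right noetherian;
\item for every finitely generated commutative domain $C$ over $\kk$, every
finitely generated graded right $A\otimes C$-module is generically flat
over $C$;
\item every $\Hilb_h$ is represented by a projective scheme.
\end{enumerate}
\end{theorem}

The proof is elementary, and the statement may be known to some experts. It is
the starting point for the next theorem, which says in every dimension that the
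commutative surface in the examples cannot be avoided. If a graded module $P$
is critical, the germs of its partially defined degree zero endomorphisms form
a division algebra $\Delta(P)$. In the commutative case this is the function
field of the support of $P$.

\begin{theorem}\label{ithm-min}
Suppose that $A$ is not strongly right noetherian. Then there is a critical
cyclic graded $A$-module $P$, of Krull dimension at least $3$, such that the
rational function field $\kk(s,t)$ embeds in a matrix algebra over $\Delta(P)$.
In particular, if $\Kdim A\le 2$ then $A$ is strongly right noetherian.
\end{theorem}

Now let $A$ be a domain, and let $D$ be the degree zero part of its graded
quotient ring. We call $A$ \emph{birationally PI} if $D$ is finite-dimensional
over its centre. The central theorem of the paper is the following.

\begin{theorem}\label{ithm-surface}
Let $A$ be a right noetherian connected graded domain with $\GKdim A<4$ and
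$\Kdim A\le 3$.
\begin{enumerate}
\item If $A$ is not birationally PI, then $A$ is strongly right noetherian.
\item In general, $A$ is strongly right noetherian if and only if $\Hilb_h$ is
represented by a projective scheme for every bounded $h$.
\end{enumerate}
\end{theorem}

Thus generic flatness and projective Hilbert schemes are available on every
such surface that is not birationally PI. We assume no $\chi$ condition, no
dualizing complex, no normal element and no generation in degree one, and
nothing about $D$. The possible exceptions are birational to orders on
commutative surfaces. When $D$ is commutative and $\GKdim A=3$, noetherian
algebras of this kind are classified in \cite{RS2,Si1}. If such an algebra is
generated in degree one and is not strongly noetherian, then it is a na\"ive
blow-up in large degree.

We have not been able to remove the hypothesis $\Kdim A\le3$. It follows from
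the growth hypothesis whenever GK-dimension is integer-valued and finitely
partitive on finitely generated graded modules, for instance when $A$ has finite
global dimension (see \cite[\S8.3]{MR}). We know of no noetherian connected
graded algebra whose Krull dimension exceeds its GK-dimension.

One dimension higher, points do not detect the failure.

\begin{theorem}\label{ithm-example}
There is a left and right noetherian connected graded domain $A$ of
GK-dimension $4$, generated in degree one, that is not strongly right
noetherian, although $\Hilb_h$ is represented by a projective scheme for every
bounded $h$.
\end{theorem}

Here is the idea behind Theorems~\ref{ithm-min} and~\ref{ithm-surface}. Choose
a smallest module $P$ whose families of factor modules fail to be generically
flat. Up to harmless terms, a family of submodules of $P$ over $C$ is a right
ideal of $\Delta(P)\otimes C$, and we show that a \emph{projective} right ideal
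causes no trouble. So $\Delta(P)\otimes K$ fails to be hereditary for some
field $K$, and this produces two algebraically independent commuting matrices.
On a surface, a growth estimate then forces $D$ to be PI.

Induction on critical modules was used by Rogalski \cite{Ro3} to study
extension of the base field. The relation between subfields of matrix rings and
polynomial rings over a division algebra goes back to Amitsur--Small \cite{AmS}
and Resco \cite{Re}. Our growth estimate is a graded relative of results of
Zhang \cite{Zh2} and Bell \cite{Be}. The algebra in Theorem~\ref{ithm-example}
is an idealizer, in the tradition of \cite{St,Ro2,Si2}. Its new feature is that
the module being idealized has no points on it.

\section{Background}\label{BACKGROUND}

Until Section~\ref{EXAMPLE}, $A$ is a right noetherian connected graded
$\kk$-algebra. Modules over graded rings are graded right modules, and
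homomorphisms preserve degree. Krull dimension is computed from the lattice of
graded submodules, so a nonzero finitely generated module has Krull dimension
$0$ exactly when it is finite-dimensional. We use freely that an
$\mathbb N$-graded ring is right noetherian once its graded right ideals are
finitely generated.

For a commutative $\kk$-algebra $C$, placed in degree zero, a subscript $C$
denotes $-\otimes_\kk C$. An \emph{affine domain} is a finitely generated
commutative domain over $\kk$. Let $C$ be one, with fraction field $K$. Then
$A_C$ is right noetherian. For a $C$-module $M$ we write $M_K=M\otimes_CK$, and
$M(p)=M\otimes_C\kk(p)$ for a closed point $p\in\Spec C$. To \emph{shrink} $C$
is to invert a nonzero element.

Let $M$ be a finitely generated $A_C$-module. Its \emph{generic Hilbert
function} is $n\mapsto\dim_K(M_n)_K$. It is \emph{generically flat} if it is
$C$-flat after shrinking $C$. Each $M_n$ is a finitely generated $C$-module, so
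this property depends only on the large degrees of $M$. It passes to
extensions, and to kernels of surjections between generically flat modules.

\begin{lemma}\label{lem-field}
Let $K\supseteq\kk$ be a field. Then $A_K$ is right noetherian. If $K$ is
finitely generated over $\kk$, then $\Kdim P_K\le\Kdim P$ for every finitely
generated $A$-module $P$.
\end{lemma}
\begin{proof}
The first statement is \cite[Theorem~5.1]{ASZ}. For the second, $A$ and $P$ are
defined over a countable subfield $\kk_0$. The algebraically closed fields
$\overline K$ and $\kk$ have the same transcendence degree over $\kk_0$, so they
are isomorphic over $\kk_0$. Hence $P_{\overline K}$ and $P$ have isomorphic
lattices of submodules. The lattice of $P_K$ embeds in that of
$P_{\overline K}$.
\end{proof}

For a commutative $\kk$-algebra $C$, the set $\Hilb_h(C)$ consists of the right
ideals $J\subseteq A_C$ such that $(A_C/J)_n$ is projective of rank $h(n)$ for
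all $n$. The same problem for $A/A_{>n}$ is represented by a closed subscheme
$Y_n$ of a product of Grassmannians, and $\Hilb_h=\varprojlim Y_n$. As usual,
the empty scheme counts as projective.

\section{Hilbert functors and generic flatness}\label{HILB}

In this section we prove Theorem~\ref{ithm-hilb}. We will need to treat one
Hilbert function at a time.

\begin{proposition}\label{prop-hilb}
The functor $\Hilb_h$ is represented by a projective scheme if and only if, for
every affine domain $C$, every module $A_C/J$ with generic Hilbert function $h$
is generically flat.
\end{proposition}
\begin{proof}
Suppose that $\Hilb_h$ is a projective scheme. After shrinking $C$, the point
$J_K\in\Hilb_h(K)$ extends to some $J'\in\Hilb_h(C)$. The finitely generated
right ideals $J$ and $J'$ agree over $K$, so they agree after shrinking again.

For the converse we first replace $Y_n$, as in \cite{NS1}, by the
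scheme-theoretic image of $Y_m\to Y_n$ for $m\gg n$. This does not change the
limit. The maps $Y_m\to Y_n$ are now proper and scheme-theoretically
surjective. Give each $Y_n$ the constructible topology. The inverse limit
$\Omega$ of the underlying sets is then compact.

A point $y=(y_n)\in\Omega$ determines a right ideal $J_y$ of $A_F$ with Hilbert
function $h$, where $F=\varinjlim\kk(y_n)$. By Lemma~\ref{lem-field}, $J_y$ is
generated in degrees $\le n$ for some $n$. Let $\Spec C$ be a dense affine open
subset of the reduced closure of $y_n$, and let $J\subseteq A_C$ be generated by
the universal truncated ideal. Then $J$ generates $J_y$ over $F$, so $A_C/J$ has
generic Hilbert function $h$. Shrink $C$ to make it flat. If $y'\in\Omega$ and
$y'_n\in\Spec C$, then $J_{y'}$ contains the specialization of $J$ and has the
same Hilbert function. So $J_{y'}$ is also generated in degrees $\le n$.

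By compactness, a single $n$ works for all points of $\Omega$. Let $m\ge n$.
Every point of $Y_m$ lifts to $\Omega$, so by Nakayama's lemma the universal
ideal on $Y_m$ is generated in degrees $\le n$. Thus $Y_m\to Y_n$ is a proper
monomorphism, that is, a closed immersion. It is therefore an isomorphism, and
$\Hilb_h=Y_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-hilb}]
A finitely generated module is an iterated extension of shifted cyclic modules,
so (2) and (3) are equivalent by Proposition~\ref{prop-hilb}. The implication
(1)$\Rightarrow$(2) is \cite[Theorem~0.1]{ASZ}.

Assume (2), and suppose that $A_C$ is not right noetherian for some commutative
noetherian $C$. By noetherian induction we may assume that $A_{C/fC}$ is right
noetherian for all $f\ne0$. Then $C$ is a domain: if $fg=0$ with $f,g\neq0$,
both $A_C/fA_C$ and $fA_C$ would be noetherian. Let $K$ be its fraction field.

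Let $J\subseteq A_C$ be a right ideal. By Lemma~\ref{lem-field} there is a
finitely generated $J'\subseteq J$ with $J'_K=J_K$. The module $M=A_C/J'$ is
obtained by base change from an affine subdomain of $C$, so $M[f^{-1}]$ is flat
for some $f\ne0$. Hence $J/J'$ lies in the submodule $M'$ of elements of $M$
killed by a power of $f$.

The kernels of the surjections $M/fM\to f^iM/f^{i+1}M$ increase with $i$, so
they are constant for $i\ge i_0$, say. For such $i$, multiplication by $f$ embeds
$f^iM/f^{i+1}M$ in $f^{i+1}M/f^{i+2}M$. Thus any
$x\in M'_n\cap f^{i_0}M_n$ lies in $\bigcap_if^iM_n$. By Krull's intersection
theorem $x$ is killed by an element of $1+fC$, and so $x=0$. Therefore $M'$
embeds in the noetherian module $M/f^{i_0}M$, and $J$ is finitely generated.
This is a contradiction.
\end{proof}

\section{Commuting matrices over division algebras}\label{DIVISION}

Let $\Delta$ be a division algebra over $\kk$, and let $C$ be an affine domain.
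A nonzero $\alpha\in\Delta_C$ has nonzero value $\alpha(p)\in\Delta$ for all $p$
in a dense open set. In particular $\Delta_C$ is a domain, and it is noetherian
on both sides.

\begin{lemma}\label{lem-fibre}
If $\mf a$ is a right ideal of $\Delta_C$, then $\mf a(p)\to\Delta$ is injective
for all closed points $p$ of a dense open subset of $\Spec C$.
\end{lemma}
\begin{proof}
We may assume that there is $0\ne\alpha\in\mf a$. Let
$\alpha_1,\dots,\alpha_m$ generate $\mf a$. By the Ore condition there are
$\beta_i\ne0$ with $\alpha_i\beta_i\in\alpha\Delta_C$. If $\alpha$ and all the
$\beta_i$ are nonzero at $p$, then $\mf a(p)$ is spanned over $\Delta$ by the
class of $\alpha$, whose image in $\Delta$ is nonzero.
\end{proof}

\begin{defn}
We say that $\Delta$ \emph{contains a surface} if there is a $\kk$-algebra
embedding $\kk(s,t)\to M_n(\Delta)$ for some $n$.
\end{defn}

\begin{proposition}\label{prop-hereditary}
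If $\Delta$ does not contain a surface, then $\Delta_K$ is right hereditary for
every finitely generated field extension $K$ of $\kk$.
\end{proposition}
\begin{proof}
First, two commuting matrices $s,t$ over $\Delta$ must be algebraically
dependent over $\kk$. Indeed, $\Delta^n$ is a $(\kk[s,t],\Delta)$-bimodule of
finite length. On a composition factor each polynomial acts as zero or
invertibly, so by hypothesis some nonzero polynomial acts as zero. The product
of these polynomials kills $\Delta^n$.

Put $C_d=\kk[t_1,\dots,t_d]$, let $K_d$ be its fraction field, and put
$R_d=\Delta\otimes C_d$. We use the following form of Noether normalization:
\begin{itemize}
\item[$(*)$] a finitely generated torsion $R_d$-module, $d\geq 1$, is finitely
generated over $R_{d-1}$ after a $\kk$-linear change of $t_1,\dots,t_d$.
\end{itemize}
To see this, note that each generator is killed by a nonzero polynomial. After a
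general linear change, the leading coefficient of that polynomial in $t_d$ lies
in $\Delta$.

\begin{claim}
If $d\le r-2$, an $R_r$-module $N$ that is finitely generated over $R_d$ is
$C_r$-torsion.
\end{claim}

We use induction on $d$. The $R_d$-torsion of $N$ is an $R_r$-submodule. It is
zero if $d=0$, and otherwise it is $C_r$-torsion by $(*)$ and induction. So we
may assume that $N$ is $R_d$-torsion-free, and then it embeds in a free
$R_d$-module $R_d^n$. Suppose that $v\in N$ has zero annihilator in $C_r$. The
elements $vt_{r-1}^it_r^j$ are then linearly independent in the free
$C_d$-module $R_d^n$. Any finitely many of them remain independent over $\kk$
at the points of a dense open subset of $\Spec C_d$. As $\kk$ is uncountable,
all of them remain independent at some closed point $p$. Then $t_{r-1}$ and
$t_r$ act on the finite-dimensional $\Delta$-space $N(p)$ as algebraically
independent commuting matrices. This contradiction proves the claim.

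We now show by induction on $r$ that $\Delta_{K_r}$ is right hereditary, the
case $r=0$ being clear. It suffices to show that $N_{K_r}$ has projective
dimension at most $1$ for each finitely generated torsion $R_r$-module $N$. By
$(*)$, we may assume that $N$ is finitely generated over $R_{r-1}$. Its
$R_{r-1}$-torsion is zero if $r=1$, and otherwise vanishes over $K_r$ by $(*)$
and the claim. So we may assume that $N$ is torsion-free over $R_{r-1}$. By
induction, $N'=N\otimes_{C_{r-1}}K_{r-1}$ is projective over
$\Delta_{K_{r-1}}$. The standard exact sequence
\[0\to N'\otimes\kk[t_r]\to N'\otimes\kk[t_r]\to N'\to0\]
is then a projective resolution over $\Delta_{K_{r-1}}[t_r]$, and we localize
it.

Finally, any $K$ is finite and separable over some $K_r$. Each
$\Delta_K$-module $X$ is then a summand of $X\otimes_{K_r}K$, which has
projective dimension at most $1$.
\end{proof}

\section{Minimal failures of generic flatness}\label{MINIMAL}

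In this section we prove Theorem~\ref{ithm-min}.

\begin{defn}
A finitely generated $A$-module $P$ is \emph{tame} if, for every affine domain
$C$, every factor module of $P_C$ is generically flat. A module is
\emph{locally tame} if its finitely generated submodules are tame. A finitely
generated module is \emph{minimal} if it is not tame but all of its proper
factors are.
\end{defn}

Finite-dimensional modules are tame, and every finitely generated module that
is not tame has a minimal factor. By Theorem~\ref{ithm-hilb}, $A$ is strongly
right noetherian if and only if the module $A$ is tame.

\begin{lemma}\label{lem-tame}
Tame modules are closed under shifts, submodules, factors and extensions. If a
finitely generated $A_C$-module is locally tame as an $A$-module, then it is
generically flat.
\end{lemma}
\begin{proof}
Shifts and factors are clear. Let $P'\subseteq P$. A factor of $P_C$ is an
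extension of a factor of $(P/P')_C$ by a factor of $P'_C$, which handles
extensions. If $P$ is tame and $J\subseteq P'_C$, then $P'_C/J$ is the kernel of
$P_C/J\to(P/P')_C$, which handles submodules. A module as in the last sentence
is a factor of $G_C$, where $G$ is the $A$-submodule generated by a finite set
of $A_C$-generators.
\end{proof}

Thus the locally tame modules form a localizing subcategory of the category of
$A$-modules. Let $\pi$ be the quotient functor and $\omega$ its right adjoint
\cite{Ga}. The functor $\pi$ is exact and preserves direct sums.

Fix a minimal module $P$. No nonzero submodule of $P$ is tame, and $\pi P$ is a
simple object. So
\[\Delta=\Delta(P):=\End(\pi P)=\varinjlim_{0\ne P'\subseteq P}\Hom(P',P)\]
is a division algebra. It acts on the left on $\omega\pi P\supseteq P$, and we
put $\wt P=\Delta P$. Then $\wt P$ has no nonzero tame submodule, and $\wt P/P$
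is locally tame.

Let $C$ be a commutative $\kk$-algebra and let $\mf a$ be a right ideal of
$\Delta_C$. Define
\[\mf a\wt P=\mf a\otimes_\Delta\wt P\subseteq\wt P_C
\qquad\text{and}\qquad J(\mf a)=P_C\cap\mf a\wt P.\]
The module $\mf a\wt P/J(\mf a)$ embeds in $(\wt P/P)_C$, so it is locally tame.

\begin{lemma}\label{lem-ideal}
For every $A_C$-submodule $J\subseteq P_C$ there is a right ideal $\mf a$ of
$\Delta_C$ such that $J\subseteq J(\mf a)$ and $J(\mf a)/J$ is locally tame.
\end{lemma}
\begin{proof}
Take $\mf a=\Hom(\pi P,\pi J)\subseteq\Hom(\pi P,\pi P_C)=\Delta_C$. The object
$\pi P_C$ is a direct sum of copies of the simple object $\pi P$. So its
subobject $\pi J$ is the sum of the images of the elements of $\mf a$; that is,
$\pi J=\pi(\mf a\wt P)$. Hence the image of $J$ in
$\wt P_C/\mf a\wt P=(\Delta_C/\mf a)\otimes_\Delta\wt P$ is locally tame. This
module is a direct sum of copies of $\wt P$, so the image is zero. Thus
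$J\subseteq J(\mf a)$, and $\pi J=\pi J(\mf a)$.
\end{proof}

The next result is the key step.

\begin{proposition}\label{prop-key}
Let $C$ be an affine domain with fraction field $K$, and let $\mf a$ be a right
ideal of $\Delta_C$. If $\mf a_K$ is a projective $\Delta_K$-module, then
$P_C/J(\mf a)$ is generically flat.
\end{proposition}
\begin{proof}
Write $J=J(\mf a)$. Its formation commutes with shrinking $C$. A surjection
$\Delta_C^r\to\mf a$ splits over $K$, and hence after shrinking. Tensoring with
$\wt P$ gives a decomposition of $A_C$-modules
\[\wt P_C^{\,r}=\mf a\wt P\oplus X.\]
Let $J'$ be the projection of $P_C^r$ to $X$. Then $J\oplus J'$ is a finitely
generated $A_C$-module, and $\wt P^{\,r}_C/(J\oplus J')$ is locally tame. Choose
a finitely generated $A$-submodule $G\subseteq\wt P^{\,r}$ with
$J\oplus J'\subseteq G_C$. By Lemma~\ref{lem-tame} we may shrink $C$ so that
$G_C/(J\oplus J')$ is flat. We may also assume that the conclusion of
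Lemma~\ref{lem-fibre} holds at every closed point $p$.

By flatness, $J(p)\to G\subseteq\wt P^{\,r}$ is injective. This map factors
through $\mf a(p)\otimes_\Delta\wt P$. Thus the first map in
\[J(p)\longrightarrow\mf a(p)\otimes_\Delta\wt P\longrightarrow\wt P\]
is injective, and the second is injective by Lemma~\ref{lem-fibre}. The
composite is the natural map $J(p)\to P\subseteq\wt P$. Therefore
$\Tor_1^C((P_C/J)_n,\kk(p))=0$ for all $n$ and $p$, and $P_C/J$ is flat.
\end{proof}

\begin{theorem}\label{thm-min}
If $P$ is minimal, then $\Delta(P)$ contains a surface and $\Kdim P\ge3$.
\end{theorem}
\begin{proof}
Suppose that $\Delta$ does not contain a surface. Let $C$ be an affine domain,
let $J\subseteq P_C$, and take $\mf a$ as in Lemma~\ref{lem-ideal}. Then
$J(\mf a)/J$ is generically flat by Lemma~\ref{lem-tame}, and $P_C/J(\mf a)$ is
generically flat by Propositions~\ref{prop-hereditary} and~\ref{prop-key}. So
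$P$ is tame, a contradiction.

Now let $L=\kk(s,t)\subseteq M_n(\Delta)$. The ring $M_n(\Delta_L)$ is free as a
left module over $L\otimes_\kk L$, which is a commutative noetherian ring of
dimension $2$. So $\Kdim\Delta_L\ge2$, as in \cite{Re}. Let
$\mf a\subsetneq\mf a'$ be right ideals of $\Delta_L$. Then
$\pi(J(\mf a')/J(\mf a))$ is a nonzero sum of copies of $\pi P$, so
$J(\mf a')/J(\mf a)$ is nonzero in infinitely many degrees. It therefore has
Krull dimension at least $1$ over $A_L$. By induction on $i$, using descending
chains, $\Kdim(\mf a'/\mf a)\ge i$ implies
$\Kdim(J(\mf a')/J(\mf a))\ge i+1$. Thus $\Kdim P_L\ge3$, and
Lemma~\ref{lem-field} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-min}]
The module $A$ has a minimal factor. Every nonzero submodule of a minimal module
is minimal, and some nonzero submodule is cyclic and critical. Apply
Theorem~\ref{thm-min} to it.
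\end{proof}

\section{Noncommutative surfaces}\label{SURFACES}

In this section $A\ne\kk$ is a domain with $\GKdim A<4$. It is an Ore domain on
both sides, since it has finite GK-dimension. Let $Q$ be its graded quotient
ring, let $D=Q_0$, and put $a_m=\dim A_m$. If $A_e\ne0$ then $a_m\le a_{m+e}$
for all $m$. It follows that
\begin{equation}\label{growth}
a_m=O(m^\gamma)\quad\text{for some }\gamma<3.
\end{equation}

\begin{lemma}\label{lem-fg}
For some $e>0$, the fractions $ab^{-1}$ with $0\ne a,b\in A_e$ generate $D$ as a
division algebra.
\end{lemma}
\begin{proof}
By taking common denominators, it is enough to show that $D$ is finitely
generated. Fix $0\ne w\in A_l$ with $l>0$, and put $\theta(x)=wxw^{-1}$. The
Veronese ring $A^{(l)}$ is right noetherian \cite[Proposition~5.10]{AZ1}, so it
has finitely many generators $y_i\in A_{lm_i}$. Put $F=\{y_iw^{-m_i}\}$ and
$m=\max m_i$. Then $Fw^m\subseteq A_{lm}$, and the sets $\theta^i(F)$,
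$i\in\mathbb Z$, generate $D$.

Let $D_j$ be the division algebra generated by the $\theta^i(F)$ with
$0\le i<j$. Suppose that $\theta^j(F)\not\subseteq D_j$ for all $j\ge1$, and
choose $f_i\in F$ with $\theta^{mi}(f_i)\notin D_{mi}$. For
$\epsilon_i\in\{0,1\}$ we have
\[w^m(f_1^{\epsilon_1}w^m)\cdots(f_N^{\epsilon_N}w^m)
=\theta^m(f_1)^{\epsilon_1}\cdots\theta^{mN}(f_N)^{\epsilon_N}\,w^{m(N+1)}.\]
The first $N-1$ factors on the right lie in $D_{mN}$. So by induction on $N$
these $2^N$ elements of $A_{lm(N+1)}$ are linearly independent, contradicting
\eqref{growth}. Thus $\theta^j(F)\subseteq D_j$ for some $j$, and then $D_j$
contains $\theta^i(F)$ for all $i\ge0$. The same argument, using the products
$(f_N^{\epsilon_N}w^m)\cdots(f_1^{\epsilon_1}w^m)$, deals with $i\le0$.
\end{proof}

\begin{proposition}\label{prop-PI}
If $D$ contains a surface, then $D$ is finite-dimensional over its centre $Z$,
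and $Z$ is a finitely generated field of transcendence degree at most $2$
over $\kk$.
\end{proposition}
\begin{proof}
Let $L=\kk(s,t)\subseteq M_n(D)$ act on the left on the column space
$Q^{\oplus n}$, and put $V=\kk+\kk s+\kk t$. Take $e$ as in Lemma~\ref{lem-fg}.
After enlarging $e$, there is $0\ne b\in A_e$ such that $bs$ and $bt$ have
entries in $A_e$. Then $VA_m^{\oplus n}\subseteq b^{-1}A_{m+e}^{\oplus n}$ for
all $m$. By \eqref{growth} there are infinitely many $j$ with
$a_{(j+1)e}\le(1+3/j)a_{je}$. Fix a large such $j$, and put $m=je$ and
$U=A_m^{\oplus n}$. Then $\dim VU\le(1+3/j)\dim U$.

We first find a part of $U$ that is large compared with its rank over $L$. We
use the linear form of Petridis's proof of Pl\"unnecke's inequality
\cite{Pe,Le}. Choose a nonzero subspace $U'\subseteq U$ minimizing
$\kappa=\dim VU'/\dim U'$. We claim that
\[\dim EVU'\le\kappa\dim EU'\]
for every finite-dimensional subspace $E\subseteq L$. Write $E=E_0\oplus\kk f$
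and put $U_0=\{u\in U':fu\in E_0U'\}$. Since $L$ is commutative,
$fVU_0\subseteq E_0VU'$. Hence
\[\dim EVU'-\dim E_0VU'\le\dim VU'-\dim VU_0
\le\kappa(\dim U'-\dim U_0)=\kappa(\dim EU'-\dim E_0U'),\]
and the claim follows by induction on $\dim E$. In particular,
\[\binom{j+2}{2}\dim_LLU'\le\dim V^jU'\le(1+3/j)^j\dim U'\le21\dim U'.\]

Now choose a nonzero $L$-subspace $W\subseteq LU$ maximizing
$\mu=\dim(U\cap W)/\dim_LW$. By the last display, $\mu\ge j^2/42$. By
maximality, the image of $U\cap W$ in any $L$-linear quotient $\overline W$ of
$W$ has dimension at least $\mu\dim_L\overline W$. Filter $WA_m$ by adding the
subspaces $Wa$ one at a time, as $a$ runs through a basis of $A_m$. Each
successive factor is an $L$-linear quotient of $W$. Therefore
\[n\,a_{2je}\ge\dim\,(U\cap W)A_m\ge\frac{j^2}{42}\dim_LWA_m.\]

As $j$ is large, \eqref{growth} gives $\dim_LWA_m<j$. So the nondecreasing
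sequence $\dim_LW(A_e)^i$, $0\le i\le j$, has two equal consecutive terms. This
gives a nonzero finite-dimensional $L$-subspace $W'\subseteq Q^{\oplus n}$ with
$W'a=W'A_e$ for all $0\ne a\in A_e$. Right multiplication by a nonzero element
of $D$ is injective and $L$-linear, so $\{d\in D:W'd\subseteq W'\}$ is a
division subalgebra. By the choice of $e$ it is all of $D$.

Thus $D^{\mathrm{op}}$ embeds in the matrix algebra $\End_L(W')$. By Kaplansky's
theorem, $D$ is finite-dimensional over $Z$. The subring $ZL\subseteq\End_L(W')$
is commutative and finite-dimensional over $L$, so $Z$ embeds in a finite field
extension of $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-surface}]
Suppose that $A$ is not strongly right noetherian. Since $A$ is a domain, its
proper factor modules have Krull dimension at most $2$, so they are tame by
Theorem~\ref{thm-min}. Hence $P=A$ is minimal, and the tame modules are exactly
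the finitely generated Goldie torsion modules. Thus $\Delta(P)=D$ and
$\wt P\subseteq Q$. By Theorem~\ref{thm-min} and Proposition~\ref{prop-PI}, $A$
is birationally PI. This proves (1).

One direction of (2) is contained in Theorem~\ref{ithm-hilb}. For the other,
keep the assumption above, and suppose that $\Hilb_h$ is projective for all
bounded $h$. By Proposition~\ref{prop-hilb}, every finitely generated
$A_C$-module with bounded generic Hilbert function is then generically flat. We
will show that $A$ is tame, which is a contradiction. By
Lemmas~\ref{lem-tame} and~\ref{lem-ideal}, it is enough to show that
$A_C/J(\mf a)$ is generically flat for each right ideal $\mf a\subseteq D_C$.

The ring $Z_K$ is a localization of a smooth affine $K$-algebra of dimension at
most $2$. So it is regular, and its height two primes have finite codimension
over $K$. The algebra $D_K$ is Azumaya over $Z_K$. Let $\mf a'\supseteq\mf a$ be
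a right ideal of $D_C$ such that $\mf a'_K/\mf a_K$ is the largest submodule of
$D_K/\mf a_K$ that is finite-dimensional over $K$. Then $D_K/\mf a'_K$ has no
associated prime of height two in $Z_K$. By the Auslander--Buchsbaum formula,
$\mf a'_K$ is projective over $Z_K$, and hence over $D_K$. So $A_C/J(\mf a')$ is
generically flat by Proposition~\ref{prop-key}.

Finally, $J(\mf a')/J(\mf a)$ embeds in $(\mf a'/\mf a)\otimes_DQ$. Each $Q_m$
has dimension at most one over $D$, so the generic Hilbert function of this
module is bounded by $\dim_K(\mf a'_K/\mf a_K)$. Hence it is generically flat,
and so is $A_C/J(\mf a)$.
\end{proof}

\section{A threefold with well-behaved points}\label{EXAMPLE}

In this section we prove Theorem~\ref{ithm-example}. It is convenient to
produce the failure for left modules, and to pass to the opposite ring at the
end. All one-sided ideals are graded, and $\qgr$ denotes the category of
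finitely generated graded modules modulo finite-dimensional ones.

Let $E$ be an elliptic curve, let $\tau$ be translation by a point $\xi$ of
infinite order, and let $\mf d$ be an effective divisor of degree $3$. These
data are defined over a countable algebraically closed subfield $\kk_0$. Fix
$q\in\kk\smallsetminus\kk_0$. Put $\mf d[i,j]=\sum_{i\le l<j}\tau^{-l}\mf d$,
and let
\[B=\bigoplus_{n\ge0}H^0(E,\sO(\mf d[0,n]))\,z^n\subseteq\kk(E)[z^{\pm1};\tau],
\qquad zf=(f\circ\tau)z.\]
This twisted homogeneous coordinate ring is generated in degree one. By
\cite{AV}, on either side $\qgr B$ is the category of coherent sheaves on $E$,
and degree shift translates supports by $\pm\xi$. Since $\xi$ has infinite
order, every nonzero ideal of $B$ has finite codimension.

\begin{lemma}\label{lem-univ}
If $\Lambda$ is a noetherian $\kk$-algebra, then $B\otimes\Lambda$ is
noetherian. The same holds with $\kk_0$ in place of $\kk$.
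\end{lemma}
\begin{proof}
This is the argument of \cite{AV}; compare \cite[\S4]{ASZ}. By symmetry we
consider a right ideal $J$, with $\Lambda$ in degree zero. The sheaves of right
ideals of $\sO_E\otimes\Lambda$ generated by $J_nz^{-n}\sO(-\mf d[0,n])$
increase with $n$, so they equal a fixed $\mathcal J$ for $n\ge m$, say.
Generators of the $\Lambda$-module $J_m$ give a surjection
$(\sO(-\mf d[0,m])\otimes\Lambda)^r\to\mathcal J$. Its kernel is a factor of
$\mathcal G\otimes\Lambda$ for a coherent sheaf $\mathcal G$, so its twist by
$\mf d[0,n]$ has no $H^1$ for $n\gg0$. For such $n$ we get
$J_mB_{n-m}=H^0(\mathcal J(\mf d[0,n]))z^n\supseteq J_n$.
\end{proof}

Let $S=B^{\mathrm{op}}\otimes B$, bigraded by $S_{i,j}=B_i\otimes B_j$ and
graded by total degree. It is a domain of GK-dimension $4$, being a subring of a
skew Laurent ring over $\kk(E\times E)$. It is strongly noetherian by
Lemma~\ref{lem-univ}. Let $\Theta$ be $B$ regarded as a right $S$-module, with
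$\theta\cdot(a\otimes b)=a\theta b$. Then $\Theta=S/I$, where $I$ is generated
by the elements $b\otimes1-1\otimes b$ with $b\in B_1$. Every nonzero submodule
of $\Theta$ has finite codimension.

Let $\phi$ be the automorphism of $S$ that is multiplication by $q^i$ on
$S_{i,j}$. Let $T$ be the Zhang twist \cite{Zh1} of $S$, with product
$w*w'=w\phi^n(w')$ for $w\in S_n$. For any commutative $C$, the rings $T_C$ and
$S_C$ have the same right ideals. The left ideals of $T_C$ are the subspaces
$J^\phi=\bigoplus_n\phi^n(J_n)$, where $J$ is a left ideal of $S_C$. So $T$ is a
strongly noetherian domain generated in degree one, and $\Theta=T/I$ is a right
$T$-module. Since $(I*J^\phi)_n=(I\phi^n(J))_n$, we have
\begin{equation}\label{twist}
\Tor_i^T(\Theta,T_C/J^\phi)_n=\Tor_i^S(\Theta,S_C/\phi^n(J))_n\qquad(i=0,1).
\end{equation}
Our example will be the opposite of a Veronese ring of
\[R=\kk+I\subseteq T.\]

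We first describe $\Theta$ geometrically. For $\alpha=(i,j)\in\mathbb N^2$, put
\[\mf D_\alpha=\mf d[0,i]\times E+E\times\mf d[-j,0],\qquad
\rho^\alpha=(\tau^i,\tau^{-j}).\]
The map $w\mapsto\hat w$ sending $fz^i\otimes z^jg$ to $f(x)g(y)$ identifies
$S_\alpha$ with $H^0(E\times E,\sO(\mf D_\alpha))$. Let
$\gamma_n:E\to E\times E$ be the map $x\mapsto(x,\tau^nx)$. For bihomogeneous
$w'$, and for $w\in S_\alpha$ and $hz^{n-i-j}\in\Theta$, direct calculation
gives
\begin{equation}\label{symbols}
\widehat{w'w}=(\hat w'\circ\rho^\alpha)\,\hat w,\qquad
(hz^{n-i-j})\cdot w=(h\circ\tau^i)(\hat w\circ\gamma_n)z^n.
\end{equation}

\begin{lemma}\label{lem-bigraded}
Let $F_2\to F_1\to F_0$ be an exact sequence of finitely generated bigraded free
left $S$-modules, with generators in bidegrees in $\mathbb N^2$. Then
$(\Theta\otimes_SF_\bullet)_n$ is exact for $n\gg0$. The same holds over any
field containing $\kk_0$.
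\end{lemma}
\begin{proof}
We may assume that the field is algebraically closed. Extend the sequence by a
term $F_3$. For $\beta\ge\alpha$, the map $w\mapsto\hat w\circ\rho^\alpha$
identifies $S(-\alpha)_\beta$ with $H^0(\sO(\mf D_\beta-\mf D_\alpha))$. By
\eqref{symbols}, the differentials become matrices of rational functions that do
not depend on $\beta$. So we obtain a complex $\sF_\bullet$ of sums of the
invertible sheaves $\sO(-\mf D_\alpha)$, with
$H^0(\sF_\bullet(\mf D_\beta))=(F_\bullet)_\beta$ for large $\beta$. The divisor
$\mf D_{(m,m)}$ is numerically $m$ times an ample divisor. By Fujita's vanishing
theorem \cite[Theorem~1.4.35]{La}, twisting a given coherent sheaf by it for
$m\gg0$ kills higher cohomology and gives a globally generated sheaf. Hence
$\sF_\bullet$ is exact at $\sF_1$ and $\sF_2$.

Next, $\gamma_n^*\mf D_\alpha=\mf d[0,i]+\mf d[n-j,n]$. So by \eqref{symbols},
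for $n\gg0$ the maps $hz^{n-i-j}\mapsto h\circ\tau^i$ give an isomorphism of
complexes
\[(\Theta\otimes_SF_\bullet)_n\cong
H^0\bigl(E,(\gamma_n^*\sF_\bullet)(\mf d[0,n])\bigr).\]
The divisors $\gamma_n(E)$ are pairwise disjoint. For $n\gg0$ they contain no
associated point of the cokernel of $\sF_1\to\sF_0$, so
$\gamma_n^*\sF_\bullet$ is still exact in degrees $1$ and $2$. Also
$(\gamma_n^*\sF_3)(\mf d[0,n])$ is a sum of invertible sheaves of positive
degree, so its image has no $H^1$. The lemma follows.
\end{proof}

The twist by $q$ extends this to all modules. The next result plays the role
that critical density plays for na\"ive blow-ups, and is a form of the critical
transversality of \cite{Si2}.

\begin{proposition}\label{prop-transverse}
\mbox{}
\begin{enumerate}
\item For every left ideal $J$ of $T$, the space
$\Tor_1^T(\Theta,T/J)=(I\cap J)/(I*J)$ is finite-dimensional.
\item For every right ideal $J$ of $T$, the space $\{x:x*I\subseteq J\}/J$ is
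finite-dimensional.
\item The algebra $R$ is left and right noetherian.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By \eqref{twist}, we must show that $\Tor_1^S(\Theta,S/\phi^n(J))_n=0$ for
$n\gg0$, where $J$ is now a left ideal of $S$. We may work over a finitely
generated extension $F$ of $\kk_0(q)$ over which $J$ is defined. Choose a
discrete valuation ring $O\supseteq\kk_0$ with fraction field $F$ and with $q$
in its maximal ideal. Here subscripts $O$ and $F$ denote base change from
$\kk_0$.

The \emph{initial term} of a homogeneous element is its nonzero bihomogeneous
component of smallest first degree. The initial terms of elements of $J$ span a
bigraded left ideal $J_0\subseteq S_F$. Since $S_O$ is noetherian, the $O$-flat
module $S_O/(J_0\cap S_O)$ has a finitely generated bigraded free resolution
beginning $F_2\to F_1\to S_O$. Call its differential $d_0$. It remains exact over
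the residue field of $O$.

As in the theory of Gr\"obner bases, over $F$ this sequence lifts to the start
of a resolution of $S_F/J$. The lift has the same free modules, and its
differential is a finite sum $\sum_{l\ge0}d_l$, with $d_l$ of bidegree $(l,-l)$.
Conjugate it by the map that is multiplication by $q^{ni}$ in bidegree $(i,j)$.
We find that
\[d^{(n)}=\sum_{l\ge0}q^{nl}d_l\]
is the start of a resolution of $S_F/\phi^n(J)$. For $n\gg0$, the map $d^{(n)}$
is defined over $O$ and has the same reduction as $d_0$. Thus
$(\Theta_O\otimes F_\bullet)_n$, with differential $d^{(n)}$, is a complex of
finite free $O$-modules. For $n\gg0$ its reduction is exact by
Lemma~\ref{lem-bigraded}, so it is exact over $F$.

(2) The shifts of $\Theta$ are simple objects of $\qgr T$. They are pairwise
non-isomorphic, since $\dim\Theta_m=3m$ for $m>0$. A nonzero element of
$(T/J)_n$ killed by $I$ gives a map $\Theta(-n)\to T/J$, which is nonzero in
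$\qgr T$ if $n$ is large. A noetherian object has only finitely many
non-isomorphic simple subobjects, so only finitely many $n$ occur.

(3) This is the criterion of \cite{St} and
\cite[Propositions~2.1 and~2.2]{Ro2}; we recall the argument. If $H\subseteq I$
is a left ideal of $R$ and $J=T*H$, then $I*J\subseteq H\subseteq I\cap J$. If
$H\subseteq I$ is a right ideal of $R$, then $J=H*I$ is a right ideal of $T$,
and $J\subseteq H\subseteq\{x:x*I\subseteq J\}$. In either case, along an
ascending chain of ideals $H$ the ideals $J$ stabilize. The chain itself then
stabilizes by (1) or (2).
\end{proof}

\begin{lemma}\label{lem-degree1}
The subspace $T_1*I$ has finite codimension in $T$. For $m\gg0$, the Veronese
ring $R^{(m)}$ is generated in degree one.
\end{lemma}
\begin{proof}
We have $T_1*I=\phi(S_1I)$. The right $S$-module $S_{\ge1}/S_1I$ is a factor of
$S_1\otimes_\kk\Theta$. The endomorphism ring of the simple object $\Theta$ of
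$\qgr S$ is $\kk$, because an endomorphism of a tail of $\Theta$ has an
eigenvalue. Suppose that $S_{\ge1}/S_1I$ is infinite-dimensional. Then there is
a nonzero linear form $\ell$ on $S_1$ such that $\ell\otimes1$ kills the kernel
of $S_1\otimes\Theta\to S_{\ge1}/S_1I$ in large degrees. It then does so in all
degrees, as $\Theta$ has no finite-dimensional submodule. This kernel contains
$(a\otimes1)\otimes b-(1\otimes b)\otimes a$ for all $a,b\in B_1$. So
$\ell(a\otimes1)b=\ell(1\otimes b)a$ for all $a$ and $b$, which forces $\ell=0$.
This proves the first statement.

For $m\gg0$ and $j\ge1$ we now have
$I_m*I_{jm}=I_1*T_{m-2}*T_1*I_{jm}=I_1*T_{(j+1)m-1}=I_{(j+1)m}$.
\end{proof}

\begin{proposition}\label{prop-bounded}
Let $C$ be an affine domain and let $H$ be a left ideal of $R_C$. If $R_C/H$ has
bounded generic Hilbert function, then it is generically flat.
\end{proposition}
\begin{proof}
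Put $\mf b_l=B_{\ge l}\otimes B_{\ge l}$. This is a $\phi$-stable ideal of both
$S$ and $T$. We first show that, over any extension field, a finitely generated
left $S$-module $X$ with bounded Hilbert function is killed by some $\mf b_l$.
We may assume that the field is algebraically closed. Regard $X$ as a
$B$-bimodule. As a left $B$-module it defines a sheaf of finite length on $E$.
Right multiplication by an element of $B_l$ maps this sheaf to its $l$th shift,
and the two have disjoint supports for $l\gg0$. So $XB_{\ge l}$ lies in the
sub-bimodule of elements killed on the left by some $B_{\ge l'}$. That
sub-bimodule is finitely generated, so one $l'$ works for all its elements. This
proves the assertion.

We may assume that $H\subseteq I_C$, since otherwise $R_C/H$ is zero after
shrinking. Put $J=T_C*H$ and $N=T_C/J$. Shrink $C$ so that $N$ is flat. The
module $I*N=I_C/(I_C\cap J)$ is a factor of $I_C/H$, so it has bounded generic
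Hilbert function. By Lemma~\ref{lem-degree1}, $N=T_1*I*N$ in large degrees, so
the same is true of $N$. By the first paragraph and flatness, $J$ contains some
$\mf b_l$.

Put $\overline T=T/\mf b_l$ and $\overline J=J/(\mf b_l)_C$. The space
$\Theta\otimes_T\overline T$ is finite-dimensional, and so is
$\Tor_1^T(\Theta,\overline T)$ by Proposition~\ref{prop-transverse}. As $N$ and
$\overline J$ are finitely generated over $\overline T_C$, both
$\Theta\otimes_TN$ and the outer terms of the exact sequence
\[\Tor_1^T(\Theta,\overline T_C)\to\Tor_1^T(\Theta,N)\to
\Theta\otimes_T\overline J\]
vanish in large degrees. Since $I*J\subseteq H\subseteq I_C\cap J$, we conclude
that $(R_C/H)_n=(I*N)_n=N_n$ for $n\gg0$.
\end{proof}

\begin{proposition}\label{prop-bad}
Let $C=\kk[\lambda,c]$. For every $m\ge1$, some cyclic left $R^{(m)}_C$-module
is not generically flat.
\end{proposition}
\begin{proof}
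Let $u$ be a nonconstant rational function on $E$ whose only pole is the origin.
Put $\delta(x,y)=u(y-x)$, so that $\delta\circ\gamma_n$ is the constant
$\lambda_n=u(n\xi)$ for $n>0$. Choose $\alpha=(l,l)$ so that $\mf D_\alpha$ minus
the polar divisor of $\delta$ is base point free. Let $W\subseteq S_\alpha$ be
its space of sections; then $\delta W\subseteq S_\alpha$. Fix $0\ne b\in B_1$.
Let $J$ be the left ideal of $S_C$ generated by
\[\delta w-\lambda w\quad(w\in W)\qquad\text{and}\qquad
1\otimes b-c\,(b\otimes1),\]
and put $N=T_C/J^\phi$.

We compute $(\Theta\otimes_TN)_n$ for $n\gg0$, using \eqref{twist} and
\eqref{symbols}. The curve $\gamma_n(E)$ misses the diagonal, so $W$ restricts
on it to a base point free system of degree $6l$. By the base point free pencil
trick, $\Theta_{n-2l}W=\Theta_n$. So the first set of relations says exactly
that $\lambda$ acts as $\lambda_n$. Thus $(\Theta\otimes_TN)_n$ is the cokernel
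of
\[B_{n-1}[c]\longrightarrow B_n[c],\qquad
\theta\longmapsto\theta b-q^nc\,b\theta.\]
This map is injective, because it is injective at $c=0$. At $c=q^{-n}$ it kills
$b^{n-1}$. So $(\Theta\otimes_TN)_n$ has a nonzero element killed by the maximal
ideal of $p_n=(\lambda_n,q^{-n})$, and it has projective dimension $2$ over $C$
at $p_n$. From the exact sequence
\[0\to(I*N)_n\to N_n\to(\Theta\otimes_TN)_n\to0\]
we see that $(I*N)_n$ and $N_n$ are not both flat at $p_n$.

For any $j_0$, the closure of $\{(jm\xi,q^{-jm}):j\ge j_0\}$ is a subgroup of
$E\times\mathbb G_m$ that maps onto both factors. No one-dimensional group maps
onto both, so it is the whole group. Hence the points $p_{jm}$ with $j\ge j_0$
are Zariski dense in $\Spec C$. The module $N$ is generically flat, since $T$ is
strongly noetherian. Therefore the cyclic module
$R_C^{(m)}/(R_C^{(m)}\cap J^\phi)$, whose degree $j$ part is $(I*N)_{jm}$ for
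$j>0$, is not generically flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-example}]
Take $m$ as in Lemma~\ref{lem-degree1}, and let $A$ be the opposite ring of
$R^{(m)}$. It is a domain of GK-dimension $4$, generated in degree one. It is
noetherian by Proposition~\ref{prop-transverse} and
\cite[Proposition~5.10]{AZ1}. It is not strongly right noetherian, by
Proposition~\ref{prop-bad} and Theorem~\ref{ithm-hilb}.

Each $\bigoplus_jR_{jm+i}$ embeds in $R^{(m)}$ by left multiplication, so $R$ is
a finitely generated right $R^{(m)}$-module. Let $H$ be a left ideal of
$R_C^{(m)}$ such that $R_C^{(m)}/H$ has bounded generic Hilbert function. The
same is then true of $R_C/(R_C*H)$, which is generically flat by
Proposition~\ref{prop-bounded}. Its $m$th Veronese is $R^{(m)}_C/H$, so this
module is generically flat as well. By Proposition~\ref{prop-hilb}, $\Hilb_h$ is
a projective scheme for every bounded $h$.
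\end{proof}

\end{document}
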